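\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}

\def\TC{\overline{\mathrm{TC}}}
\def\P{\mathrm{P}}
\def\Imm{\mathrm{Imm}}
\def\Ext{\mathrm{Ext}}
\def\Tot{\mathrm{Tot}}
\def\Z{\mathbb{Z}}
\def\F{\mathbb{F}}
\def\two{\tilde{2}}
\def\te{\tilde{\epsilon}}
\def\ul{\underline}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}

\title[Exact immersion dimensions]{The immersion dimension of a positive proportion of real projective spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Davis proved in 1984 that $\P^{2(m+\alpha(m)-1)}$ does not immerse in $\mathbb{R}^{4m-2\alpha(m)}$. We improve this by one dimension for almost all $m$, and we show that the improved bound is attained for a positive proportion of all $m$. This determines exactly the immersion dimension, and hence the topological complexity, of $\P^n$ for a set of integers $n$ of positive lower density. The immersions are deduced from classical ones by a $v_2$-periodicity theorem which trades powers of $2$ for powers of an Euler class of the group $\Z_2\times\Z_2$.
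\end{abstract}

\maketitle
\tableofcontents

\section{Topological complexity of real projective spaces}

Farber's topological complexity $\TC(Y)$ is the least $k$ such that $Y\times Y$ is covered by $k+1$ open sets, on each of which a path between the two coordinates can be chosen continuously~\cite{F}. For the real projective space $\P^n$ its computation is a much older problem. If $n\neq1,3,7$, then
\begin{equation}\label{TCImm}
\TC(\P^n)=\Imm(\P^n),
\end{equation}
the least dimension of a Euclidean space in which $\P^n$ immerses~\cite{FTY}. This is also the least $k$ for which there is a $\Z_2$-biequivariant map $S^n\times S^n\to S^k$, that is, a map which is odd in each variable~\cite{AGJ}.

Let $\alpha(n)$ be the number of ones in the binary expansion of $n$, and let $\nu(n)$ be the exponent of $2$ in $n$. Milgram~\cite{Mi} constructed immersions of $\P^n$ in dimension about $2n-\alpha(n)$. Davis~\cite{D} proved
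\begin{equation}\label{davis}
\Imm(\P^{2(m+\alpha(m)-1)})>4m-2\alpha(m),
\end{equation}
a lower bound which is typically about $2n-6\alpha(n)$. Gonz\'alez, Velasco and Wilson~\cite{GVW} studied biequivariant maps for lens spaces as a way to approach the true value of~(\ref{TCImm}) between these bounds; see~\cite{Min} for recent lower bounds at odd primes. As far as we know, the exact values in the literature all have $\alpha(n)$ small, and so concern a set of $n$ of density zero. Our main result gives exact values in a range where $\alpha(n)$ has its typical size.

\begin{theorem}\label{main}
There are positive integers $h<K$ and $D$ with the following property. Suppose that
\begin{itemize}
\item[(i)] $m\equiv 2^h \bmod 2^K$;
\item[(ii)] $\alpha(m)\equiv1\bmod D$ and $\alpha(m)>1$;
\item[(iii)] for every $j$, at most $2j/3$ of the last $j$ binary digits of $m$ are ones.
\end{itemize}
Then, for $n=2(m+\alpha(m)-1)$,
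$$\TC(\P^n)=\Imm(\P^n)=4m-2\alpha(m)+2.$$
\end{theorem}

The theorem remains true when $K$ is increased.

\begin{corollary}\label{density}
For $K$ large, the integers $n$ covered by Theorem~\ref{main} form a set of positive lower density.
\end{corollary}

The value in Theorem~\ref{main} is one more than the least value allowed by~(\ref{davis}). The missing nonimmersion holds much more generally.

\begin{theorem}\label{nonimm}
For each $t$ there is an $\alpha_0$ such that $\P^{2(m+\alpha(m)-1)}$ does not immerse in $\mathbb{R}^{4m-2\alpha(m)+1}$ whenever $\alpha(m)\geq\alpha_0$ and $\nu(2m-\alpha(m)+1)\leq t$.
\end{theorem}

Theorem~\ref{nonimm} is proved in Section~\ref{secnonimm}, by combining Davis's calculation with Adams operations in the spirit of James~\cite{J}. Theorem~\ref{main} is proved in Section~\ref{secmain}. The complete obstruction to a biequivariant map is an Euler class in stable cohomotopy. We expand it one binary digit at a time, until what is left is $2^{\alpha(m)-1}$ times a simpler class. The periodicity theorem of Section~\ref{secper} identifies this product with a $v_2$-periodic translate of the obstruction for $\alpha(m)=1$, which is controlled by an immersion of Sanderson~\cite{S}. We do not compute the constants $h,K,D$. The appendix contains the proof of Corollary~\ref{density} and a comparison with earlier work.

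\section{On powers of $2$ and Euler classes for $\Z_2\times\Z_2$}\label{secper}

Spectra are localized at $2$, and homology has coefficients in $\F_2$. Let $G=\Z_2\times\Z_2$, with nontrivial real characters $L_1$, $L_2$ and $L_3=L_1\otimes L_2$. We write $x,y,z$ for the inclusions $S^0\to S^{L_i}$, and also for the corresponding classes in $H^*BG=\F_2[x,y]$. Put
$$W=2(L_1+L_2+L_3),\qquad w=(xyz)^2\colon S^0\to S^W .$$
Let $B_n$ be the $n$-skeleton of $BG=\P^\infty\times\P^\infty$, and let $\tilde B_n\subset EG$ be its preimage.

To keep track of Adams filtration we use $H\F_2$-synthetic spectra~\cite{Ps,BHS,BHS2}. We need the following standard facts.
\begin{itemize}
\item The functor $Y\mapsto\ul Y$ to synthetic spectra is symmetric monoidal. It preserves filtered colimits, and cofiber sequences which are short exact in homology.
\item There are homotopy groups $\pi_{n,f}$, indexed by stem and filtration, and elements $\tau\in\pi_{0,-1}\ul S$ and $\two\in\pi_{0,1}\ul S$ with $\tau\two=2$. Inverting $\tau$ gives the \emph{realization} $\pi_{n,f}\ul Y\to\pi_nY$, which is bijective for $f\leq0$.
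\item $\pi_{n,f}(\ul Y/\tau)=\Ext_A^{f,n+f}(H_*Y)$, where $A$ is the Steenrod algebra. If $Y$ is bounded below with finite homotopy groups, then $\ul Y$ is $\tau$-complete.
\item The $\ul S/\tau^r$ form a tower of commutative algebras. For an algebra $R$, the Bockstein $\pi_{**}(R/\tau^r)\to\pi_{**}(R/\tau)$ is a derivation.
\end{itemize}

We next construct a finite $G$-spectrum of type $2$ through which a power of $w$ factors. The construction uses J.~Smith's idempotents, in the way Kuhn and Lloyd~\cite{KL} use them in fixed point theory. There is an idempotent $e\in\Z_{(2)}[\Sigma_{36}]$ such that, for an $\F_2$-vector space $U$, $eU^{\otimes36}\neq0$ if and only if $\dim U\geq8$ \cite[Appendix~C]{R}. Let $G$ act on $\P^7$ and $\mathbb{C}\P^7$ through two copies of the regular representation, and set
$$\mathcal E=e\,(\P^7_+)^{\wedge36},\qquad \mathcal K=e\,(\mathbb{C}\P^7_+)^{\wedge36}.$$
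The Milnor primitives $Q_0$ and $Q_1$ act nontrivially on $H^*\P^7$, so each has homology of dimension less than $8$. Hence both are acyclic on $H^*\mathcal E$, which is therefore free over $A(1)$. The module $H^*\mathcal K$ is the double of $H^*\mathcal E$.

The $G$-fixed sets of $\P^7$ and $\mathbb{C}\P^7$ are four circles and four $2$-spheres. So the geometric fixed point spectrum $\Phi^G(\mathcal E\wedge\mathcal K)$ is a nonzero retract of a finite wedge of spheres, and it has some $S^d$ as a retract. On maps between finite $G$-spectra, applying $\Phi^G$ amounts to inverting $w$. Thus, for suitable $i_0,i_1\geq0$, there are $G$-maps
\begin{equation}\label{X}
S^{-i_0W}\stackrel{\iota}{\longrightarrow}X=S^{-d-i_1W}\wedge\mathcal E\wedge\mathcal K\stackrel{\pi}{\longrightarrow}S^0,\qquad \pi\iota=w^{i_0}.
\end{equation}

For a virtual representation $\eta$, define the finite spectrum
$$\mathcal Q_n^\eta=F(\tilde B_{n+}\wedge X,\,X\wedge S^\eta)^G .$$
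Composition makes these into a graded ring spectrum. By cellular approximation, multiplication by $w$ on $\mathcal Q^\eta_{n+6}$ factors through restriction to $\mathcal Q_n^\eta$, followed by a map
$$w\colon \mathcal Q_n^{\eta}\to\mathcal Q_{n+6}^{\eta+W}.$$

From now on $C$ denotes a positive integer depending only on the data~(\ref{X}). It will be enlarged finitely many times.

\begin{theorem}\label{per}
Let $J\geq0$, and consider the elements $\two^k\in\pi_{0,k}\,\ul{\mathcal Q}^0_{6k+J}$.
\begin{itemize}
\item[(a)] There is an $\ell\leq C(J+1)$ such that $\two^k$ is in the image of $w^{k-\ell}$ for all $k\geq\ell$.
\item[(b)] If $k$ is a sufficiently large power of $2$, then $\two^k=w^kv$ for some $v\in\pi_{0,k}\,\ul{\mathcal Q}_J^{-kW}$. The restriction of $v$ to the point $B_0$ realizes to a $v_2$-self map $\Sigma^{6k}X\to X$.
\end{itemize}
\end{theorem}

Part (b) is a form of the principle that iterated root invariants of powers of $2$ are $v_2$-periodic~\cite{MR}; see~\cite{BC} for equivariant self maps in general. Its proof is modeled on that of the periodicity theorem of Hopkins and Smith~\cite{HS}. It is important for us that the exponents of $\two$ and $w$ in (b) are equal.

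We end this section with the vanishing line used throughout. Let $E=E(Q_0,Q_1,\ldots)\subset A$. Call a bounded below spectrum $Y$ of finite type \emph{$\lambda$-bounded} if $H_*Y$ has an exhaustive increasing filtration by comodules with quotients $\Sigma^iH_*(\mathcal E\wedge\mathcal K)$, $i\geq\lambda$.

\begin{lemma}\label{line}
Let $Y$ be $\lambda$-bounded. Then $\Ext^i_{A/\!/E}(\Ext^j_E(H_*Y))$ vanishes in stems less than $\lambda+6j+11i-C$. Consequently $\pi_{n,f}\ul Y=0$ for $n<\lambda+6f-C$.
\end{lemma}

\begin{proof}
For the first claim we may take $Y=\mathcal E\wedge\mathcal K$. Then $\Ext^j_E(H_*Y)=\Ext^j_E(H_*\mathcal E)\otimes H_*\mathcal K$. The first factor lies in stems at least $6j$, since $H_*\mathcal E$ is free over $E(Q_0,Q_1)$. By~\cite{AD}, $\Ext^i_A$ of a finite $A(1)$-free module vanishes in internal degrees below $6i$ minus a constant. Doubling, $\Ext^i_{A/\!/E}(H_*\mathcal K)$ vanishes in stems below $11i-C$. The second claim follows from the Cartan--Eilenberg spectral sequence and $\tau$-completeness.
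\end{proof}

\section{Proof of Theorem~\ref{per}}

We first prove the relation in $\Ext_E$, then lift it to a finite stage of a resolution, and finally show that a finite stage suffices.

By the projective bundle theorem, the Borel cohomologies of $\P^7$ and $\mathbb{C}\P^7$ satisfy the Leray--Hirsch condition over $H^*BG$. This passes to smash products, retracts and duals. Hence $M_n=H_*\mathcal Q^0_n$ is a free $H^*B_n$-module, with $M_0=H_*(X\wedge DX)$. Since $W$ is complex, the Thom isomorphism identifies $H_*\mathcal Q_n^{-kW}$ with $M_n$ as an $E$-module. The map $w\colon M_n\to M_{n+6}$ is injective. Both $M_n$ and the cokernels of the powers of $w$ are filtered by suspensions of $M_0$, so they are free over $E(Q_0,Q_1)$.

\begin{lemma}\label{algebra}
There are central classes $t\in\Ext^1_E(M_n)$, compatible as $n$ varies, such that $v_0=wt$, and $t=v_2$ when $n=0$. The map $w\colon\Ext_E(M_n)\to\Ext_E(M_{n+6})$ is injective, and $v_0$ annihilates $\Ext_E(M_{n+6}/wM_n)$.
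\end{lemma}

\begin{proof}
Consider the polynomial
$$\phi(T)=\prod_{\lambda\in H^1BG}(T+\lambda^2)=T^4+g_2T^2+wT.$$
For $i\geq2$ write $T^{2^i}\equiv f_iT+g_iT^2\bmod\phi$, with $f_i,g_i\in\F_2[x^2,y^2]$. Then $f_2=w$ and $f_{i+1}=wg_i^2$.

The ring $H^*_G\P^7$ is generated by classes $\theta$ of degree one with $\phi(\theta^2)=0$, and $Q_i\theta=(\theta^2)^{2^i}$. So the derivation $Q_i+f_iQ_0+g_iQ_1$ vanishes on this ring. It also vanishes on Chern classes and on complex Thom classes. By the Leibniz rule it vanishes on $M_n$.

Now $\Ext_E(M_n)$ is the homology of $M_n[v_0,v_1,\ldots]$ under the differential
$$\sum_{i\geq0} v_iQ_i=\Big(v_0+\sum_{i\geq2}f_iv_i\Big)Q_0+\Big(v_1+\sum_{i\geq2}g_iv_i\Big)Q_1 .$$
The sums are finite on $M_n$, and the two expressions in parentheses may replace $v_0$ and $v_1$ as polynomial variables. Since $M_n$ is $E(Q_0,Q_1)$-free, the homology is
$$(\ker Q_0\cap\ker Q_1)[v_2,v_3,\ldots],$$
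and both expressions act on it as zero. The same applies to $M_{n+6}/wM_n$. All the claims follow, with $t=\sum_{i\geq2}(f_i/w)v_i$.
\end{proof}

Let $I$ be the fiber of $\ul S\to\ul{MU}$. Then $\Tot_m=\ul S/I^{\otimes m+1}$ is the $m$-th partial totalization of $\ul{MU}^{\otimes\bullet+1}$, and is a commutative algebra. Put $\Gamma_m=\Tot_m/\tau^m$. By change of rings,
\begin{equation}\label{E1}
\pi_{**}(\ul Y\otimes\ul{MU}^{\otimes i+1}/\tau)=\Ext_E(H_*Y)\otimes P_i
\end{equation}
for a polynomial algebra $P_i$ over $\F_2$. From $E_2$ on, the spectral sequence of the tower $\ul Y\otimes \Tot_\bullet/\tau$ is the Cartan--Eilenberg spectral sequence of Lemma~\ref{line}; see~\cite[\S1.4]{Pa}.

\begin{lemma}\label{detect}
For each $J\geq0$ there is an $m\geq1$, bounded by a linear function of $J$, such that $\pi_{0,k}\ul Y\to\pi_{0,k}(\ul Y\otimes\Gamma_m)$ is injective for every $k$ and every $(-6k-J)$-bounded $Y$.
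\end{lemma}

\begin{proof}
Put $r=J+C+1$. By Lemma~\ref{line}, $\pi_{0,k}\ul Y$ injects into $\pi_{0,k}(\ul Y/\tau^r)$. In stem $0$ and total filtration $f=i+j\geq k$, the same lemma shows that the $E_2$-term vanishes for $i\geq r$. Since the connectivity of $I^{\otimes i}$ tends to infinity, the map
$$I^{\otimes i+1}\otimes\ul Y/\tau\to I^{\otimes i}\otimes\ul Y/\tau$$
is then zero on $\pi_{0,f}$ for $i\geq r$ and $f\geq k$. Filtering by powers of $\tau$, we see that $I^{\otimes 2r}\otimes\ul Y/\tau^r\to I^{\otimes r}\otimes\ul Y/\tau^r$ is zero on $\pi_{0,k}$. So $m=2r$ works.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{per}]
For $0\leq l\leq k$ and $n=6k+J$, let $Y$ be the cofiber of $w^l\colon\mathcal Q_{n-6l}^{-lW}\to\mathcal Q_n^0$. This cofiber sequence is short exact in homology, and $Y$ is $(-6k-J-C)$-bounded. Choose $m$ by Lemma~\ref{detect}, applied to $J+C$. To prove that $\two^k$ is in the image of $w^l$, it suffices to show that it maps to zero in $\pi_{0,k}(\ul Y\otimes\Gamma_m)$.

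(a) Filter $\ul Y$ by powers of $w$, $\Tot_m$ by powers of $I$, and $\ul S/\tau^m$ by powers of $\tau$. The tensor product filtration on $\ul Y\otimes\Gamma_m$ has at most $l+2m$ layers. By~(\ref{E1}) and Lemma~\ref{algebra}, $\two$ annihilates the homotopy groups of each layer. Hence $\two^{l+2m}$ annihilates $\pi_{**}(\ul Y\otimes\Gamma_m)$, and we take $\ell=2m$.

(b) Let $n$ be arbitrary for the moment, and put $R=\bigoplus_{i\geq0}\ul{\mathcal Q}_n^{-iW}$. Regard $t$ as an element of $\pi_{0,1}(R\otimes\ul{MU}/\tau)$, in the summand $i=1$. The two cofaces of $wt=v_0$ agree, since $v_0$ is the image of $\two$. Applying this on $B_{n+6}$, and using the injectivity in Lemma~\ref{algebra}, we find that the two cofaces of $t$ agree. Thus $t$ is a central cycle in the $E_1$-term~(\ref{E1}), which is an $\F_2$-algebra. We now take powers four times.

By the Leibniz rule, $t^{2^m}$ lifts to a class $t_1\in\pi_{**}(R\otimes\Tot_m/\tau)$. The commutator with $t_1$ raises the $\Tot$-filtration, which has $m+1$ layers. Since $\mathrm{ad}(t_1^{2^m})=\mathrm{ad}(t_1)^{2^m}$, the class $t_2=t_1^{2^m}$ is central. By the Leibniz rule for the $\tau$-Bocksteins, $t_2^{2^m}$ lifts to a class $t_3\in\pi_{**}(R\otimes\Gamma_m)$. With $k_1=2^{3m}$ we have
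$$w^{k_1}t_3=\two^{k_1}+\zeta\quad\mbox{in }\ \pi_{**}(\ul{\mathcal Q}^0_n\otimes\Gamma_m),$$
where $\zeta$ maps to zero in $\pi_{**}(\ul{\mathcal Q}^0_n\otimes\ul{MU}/\tau)$. So $\zeta^{m(m+1)}=0$. Also $\two$ is central and $2^m=\tau^m\two^m=0$. By the binomial theorem, $(\two^{k_1}+\zeta)^{2^i}=\two^{2^ik_1}$ for all $i$ beyond a bound depending only on $m$.

None of these exponents depends on $n$. We may therefore take $k=2^ik_1$, $l=k$ and $n=6k+J$, and conclude that $\two^k=w^kv$.

By the injectivity in Lemma~\ref{algebra}, $v$ maps to $t^k$ in $\Ext_E(M_J)$. So its restriction $f\in\pi_{6k}(X\wedge DX)$ has Adams filtration $k$ and maps to $v_2^k$ in $\Ext_E(M_0)$. The Adams spectral sequence for the connective Morava $K$-theory $k(i)_*(X\wedge DX)$ has a vanishing line of slope $1/|v_i|$. It follows that $f$ is nilpotent there for $i>2$, and that $f-v_2^k$ is nilpotent for $i=2$. Finally, $X$ is $K(0)$- and $K(1)$-acyclic. Hence $f$ is a $v_2$-self map.
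\end{proof}

\section{Proof of Theorem~\ref{nonimm}}\label{secnonimm}

Put $n=m+\alpha(m)-1$ and $k=2m-\alpha(m)$. For $L$ large, put $l=2^{L-1}-k-1$ and $\gamma=2^{L-1}-n$, so that $\nu(l)\leq t$. In this section $x,y,z\in BP^2(\P^{2n}\times\P^{2l})$ denote the Euler classes of the complexifications of $L_1,L_2,L_3$. The calculation by which Davis proves~(\ref{davis}) is
\begin{equation}\label{nonzero}
z^\gamma\neq0\quad\mbox{in }\ BP^*(\P^{2n}\times\P^{2l}).
\end{equation}
In fact he shows that this class is nonzero in $BP\langle2\rangle$-cohomology; see~\cite{D} and the introduction of~\cite[Part II]{KW}.

Suppose that $\P^{2n}$ immerses in $\mathbb{R}^{2k+1}$. Then $(2^L-2n-1)L_1$ has $2l$ independent sections over $\P^{2n}$, so $2\gamma L_3$ has a nowhere zero section over $\P^{2n}\times\P^{2l-1}$~\cite{J}. The relative Euler class is a stable cohomotopy class
$$\beta\in\pi^0\big((\P^{2n})^{-2\gamma L_1}\wedge S^{2l}\big).$$
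Under the Thom isomorphism, its image in $BP$-cohomology is a class $\omega\in BP^{2(\gamma-l)}\P^{2n}$ with $z^\gamma=\omega y^l$. As $\gamma>l$, the class $\omega$ lies in the ideal $(x)$. We show that $\omega y^l=0$.

The $x$-adic filtration of $(x)$ has quotients $(BP_*/2)\,x^j$ for $1\leq j\leq n$. Under the Thom isomorphism it is a filtration by comodules, and $\omega$ is primitive. The primitives of $BP_*/2$ are $\F_2[v_1]$, so the leading term of $\omega$ is $v_1^ex^{n-i}$ for some $e$ and $i$. Its image in $\widetilde K(\P^{2n})=\Z/2^n$ therefore has order $2^{i+1}$.

The operation $\psi^3$ is the identity on $\widetilde K(\P^{2n})$. It multiplies the Thom class by $(2+L_1)^{-\gamma}$, which acts as $1$ on $\widetilde K(\P^{2n})$, and it multiplies the generator of $\widetilde K(S^{2l})$ by $3^l$. Since $\psi^3$ fixes the image of $\beta$, we obtain
$$i+1\leq\nu(3^l-1)\leq t+2 .$$

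Thus $\omega$ is a primitive of the comodule $N=(x^{n-t-1})$. This is the $BP$-cohomology of a stunted projective space with $2t+4$ cells. By James periodicity there are only finitely many possibilities for $N$, up to suspension. Since $2^{t+2}N=0$, multiplication by $v_1^{2^{t+1}}$ preserves primitives. By induction on the filtration, the primitives of $N$ form a finitely generated module over $\Z_{(2)}[v_1^{2^{t+1}}]$.

The degrees of $\omega$ and $x^n$ differ by $2(n+l-\gamma)=6\alpha(m)-6$. So, if $\alpha(m)$ is large in terms of $t$, then $\omega\in v_1^{t+2}N$. On the other hand $2y^l=0$, and the relation $[2](x)=0$ gives $v_1x^jy^l\in(x^{j+1}y^l)$ for $j\geq2$. Hence $v_1^{t+2}Ny^l=0$, contradicting~(\ref{nonzero}).\qed

\section{Proof of Theorem~\ref{main}}\label{secmain}

The proof rests on Propositions~\ref{far}--\ref{expand} below, which are proved after the theorem has been deduced from them. We begin with the obstruction.

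For integers $a,b,c$ we write $\xi=(a,b,c)$ for the virtual representation $cL_3-aL_1-bL_2$, and we put $d(\xi)=a+b-c$. Let
$$T^\xi=(S^\xi)_{hG},\qquad F^\xi=(X\wedge S^\xi)_{hG},$$
and let $T^\xi_n$ and $F^\xi_n$ be the parts lying over $B_n$.

\begin{lemma}\label{euler}
There are classes $\epsilon(\xi)\in\pi_{-2}T^\xi$ with the following properties.
\begin{itemize}
\item[(a)] The maps $x,y,z$ take $\epsilon(\xi)$ to $\epsilon(\xi+L_1)$, $\epsilon(\xi+L_2)$, $\epsilon(\xi+L_3)$.
\item[(b)] $\epsilon(a,b,c)=0$ if $\min(a,b)\leq0\leq c$.
\item[(c)] If $0<a,b<c$, then $\epsilon(a,b,c)=0$ if and only if there is a biequivariant map $S^{a-1}\times S^{b-1}\to S^{c-1}$.
\end{itemize}
\end{lemma}

\begin{proof}
Consider the cofiber sequences $E_i\to S^0\to\tilde E_i$, where $E_i=S(\infty L_i)_+$, with boundary maps $\partial_i$. We have $E_i\wedge E_j=EG_+$ for $i\neq j$. So $\tilde E_1\wedge E_2\wedge E_3$ is contractible, and there is a composite
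$$\tilde E_1\wedge\tilde E_2\wedge\tilde E_3\stackrel{\partial_2}{\longrightarrow}\Sigma\tilde E_1\wedge E_2\wedge\tilde E_3\simeq\Sigma\tilde E_1\wedge E_2\stackrel{\partial_1}{\longrightarrow}\Sigma^2EG_+ .$$
Smash with $S^\xi$ and let $\epsilon(\xi)$ be the image of $z^cx^{-a}y^{-b}\in\pi_0^G$. Part (a) is clear. If $c\geq0$, then $\epsilon(\xi)$ is the image of the same monomial under $\partial_1\wedge\partial_2\colon\tilde E_1\wedge\tilde E_2\to\Sigma^2EG_+$. If also $a\leq0$ or $b\leq0$, the monomial exists before $x$, respectively $y$, is inverted. This gives (b).

For (c), the same description shows that $\epsilon(\xi)$ comes from the part of $T^\xi$ over $\P^{a-1}\times\P^{b-1}$. There it is Atiyah dual to the stable cohomotopy Euler class of $cL_3$. The other cells of $T^\xi$ have positive dimension and do not affect $\pi_{-2}$. The Euler class vanishes on the fourfold cover, so by transfer it is $2$-primary torsion, and nothing is lost by localizing. Since $a+b-2<2c-2$, it is the only obstruction to a nowhere zero section of $cL_3$ \cite[Part II, \S4]{CJ}. Such a section is equivalent to a biequivariant map.
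\end{proof}

Put $\te(\xi)=\iota_*\epsilon(\xi-i_0W)\in\pi_{-2}F^\xi$. By~(\ref{X}), $\pi_*\te(\xi)=\epsilon(\xi)$. We work in the groups
$$\Pi(\xi,k)=\pi_{-2,k}\,\ul F^\xi,$$
and we call $\delta=d(\xi)-6k$ the \emph{defect} of $(\xi,k)$. Lemma~\ref{line}, applied to $F^\xi$ and $F^\xi/F^\xi_n$, gives
\begin{equation}\label{near}
\begin{array}{ll}
\Pi(\xi,k)=0&\mbox{if }\ \delta\leq-C,\\[1mm]
\Pi(\xi,k)=\pi_{-2,k}\,\ul F^\xi_n&\mbox{if }\ n\geq\delta+C,\\[1mm]
\Pi(\xi,k)=\pi_{-2,k}(\ul F^\xi/\tau^r)&\mbox{if }\ 6r\geq\delta+C.
\end{array}
\end{equation}

\begin{proposition}\label{far}
Let $k,\delta\geq0$ and $\xi=(a,b,c)$. If $(\xi,k)$ has defect at most $\delta$, and
$$\min(a,b)-2k\leq-C(\delta+1),\qquad c+2k\geq C(\delta+1),$$
then $\two^k\te(\xi)=0$ in $\Pi(\xi,k)$.
\end{proposition}

This is the last enlargement of $C$.

\begin{definition}{\em
Fix $J>C$, and suppose that $d(\xi)=6s+1$. For $k\geq s$, an element of $\Pi(\xi,k)=\pi_{-2,k}\,\ul F^\xi_J$ is \emph{negligible} if its realization maps to zero under $\pi\colon F_J^\xi\to T_J^\xi$. For $k<s$, an element of $\Pi(\xi,k)$ is \emph{negligible} if it is $\tau^{s-k}$ times a negligible element of $\Pi(\xi,s)$.
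}\end{definition}

Negligible elements are closed under addition and under multiplication by $\tau$. If $\te(\xi)$ is negligible, then $\epsilon(\xi)=0$.

\begin{proposition}\label{terminal}
Let $q\geq8$ be a power of $2$. There are $J>C$ and $D>0$ such that $\two^s\te(q+1+2s,\,q+1+2s,\,2q+1-2s)$ is negligible for every positive multiple $s$ of $D$.
\end{proposition}

\begin{proposition}\label{expand}
Given $J$, there is a constant $C_J$ with the following property. Let $e\geq1$, let $N\geq C_J\,e\,2^e$ be a power of $2$, and suppose that $d(\xi+NL_3)=6s+1$ and $k\geq\max(s-e,0)$. If
$$\two^{\,k+\nu\binom Ni}\,\te\big(\xi+iL_1+(N-i)L_2\big)$$
is negligible for $0\leq i\leq N$, then $\two^k\te(\xi+NL_3)$ is negligible.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{main}]
We choose the constants in order. First take $q=2^{h+1}\geq8$ with
\begin{equation}\label{q}
2q+2^e-2e-1\geq C(6e+2)\quad\mbox{for all }e\geq0 .
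\end{equation}
Take $J$ and $D$ from Proposition~\ref{terminal}. Replace $D$ by a multiple which is divisible by $2q$ and exceeds the number $\alpha_0$ given by Theorem~\ref{nonimm} for $t=h+1$. Finally, take $K>h$ so large that $2^{K-C}\geq q+1+2C$ and
\begin{equation}\label{K}
2^{j+1}\geq C_J\,e\,2^e,\qquad 2^{j/3}\geq q+1+2e+C(6e+2)
\end{equation}
whenever $j\geq K$ and $1\leq e\leq 2j/3+1$.

Let $m$ satisfy (i)--(iii), and put $M=2m-q$ and $s=\alpha(M)=\alpha(m)-1$. Then $\nu(2m-\alpha(m)+1)=\nu(M+q-s)=h+1$. So Theorem~\ref{nonimm} gives $\Imm(\P^n)\geq4m-2\alpha(m)+2$.

For the opposite inequality, call $A$ an \emph{initial part} of $M$ if it is the sum of the $i$ largest terms of the binary expansion of $M$, for some $0\leq i\leq s$. For $|u|\leq A$ put
$$\xi(A,u)=\big(q+1+2s+M-A-u,\;\; q+1+2s+M-A+u,\;\; 2q+1-2s+2(M-A)\big).$$
Each of these triples has $d=6s+1$, and
$$\xi(0,0)=(n+1,\;n+1,\;4m-2\alpha(m)+3).$$
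Since $M+q>4s$, Lemma~\ref{euler}(c) applies to $\xi(0,0)$. So the theorem follows from the case $A=u=k=0$ of the next claim.

\smallskip\noindent
{\bf Claim.} \emph{Let $A$ be an initial part of $M$. Suppose that $u=0$, or that $A>0$ and $|u|<2^{\nu(A)}$. Then $\two^k\te(\xi(A,u))$ is negligible for all $k\geq\nu\binom{2A}{A+u}$.}

\smallskip
From $\nu\binom{i+j}{i}=\alpha(i)+\alpha(j)-\alpha(i+j)$ we get, for such $u$,
\begin{equation}\label{carries}
\nu\binom{2A}{A+u}=\begin{cases}\alpha(A),&u=0;\\ \alpha(A)+\nu(A)-\nu(u),&u\neq0.\end{cases}
\end{equation}
We prove the claim by downward induction on $A$.

\smallskip\noindent
{\bf Case $A=M$}. Here $k\geq s$. If $u=0$, apply Proposition~\ref{terminal}. If $|u|\geq q+1+2C$, the class is zero by Proposition~\ref{far} with $\delta=1$, together with~(\ref{q}). Otherwise $\nu(u)\leq K-C$, so $k\geq s+C$ by~(\ref{carries}), and the class is zero by~(\ref{near}).

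\smallskip\noindent
{\bf Case $A<M$}. Let $A'=A+2^j$ be the next initial part. Put $\rho=M-A'<2^j$ and $e=\alpha(\rho)+1$. Then $j\geq K$, and (iii) gives $e\leq2j/3+1$. By~(\ref{carries}), $k\geq\alpha(A)=s-e$. In view of~(\ref{K}), Proposition~\ref{expand} applies with $N=2^{j+1}$. It remains to treat the classes
$$\two^{k'}\te(\xi(A',u')),\qquad u'=u+i-2^j,\quad k'=k+\nu\tbinom Ni,\quad 0\leq i\leq N .$$
Since $\alpha$ is subadditive and $\alpha(2A+N)=\alpha(2A)+1$, we have $k'\geq\nu\binom{2A'}{A'+u'}$. So the induction hypothesis applies when $|u'|<2^j$.

Suppose that $|u'|\geq2^j$, and write $\xi(A',u')=(a,b,c)$. The defect is at most $6e+1$. At least $j/3$ of the last $j$ digits of $\rho$ are zeros, so $2^j-\rho\geq2^{j/3}$. Also $\rho\geq2^{e-1}-1$. Therefore
$$\min(a,b)-2k'\leq q+1+2e-2^{j/3},\qquad c+2k'\geq 2q+2^e-2e-1 .$$
By~(\ref{q}), (\ref{K}) and Proposition~\ref{far}, the class is zero.
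\end{proof}

In the next two proofs we use the evaluation pairing $\mathcal Q^\eta_n\wedge F^\xi_n\to F_n^{\xi+\eta}$. For $\theta$ in the homotopy of $\ul{\mathcal Q}_{n-6l}^{-lW}$ and $g$ in that of $\ul F^\xi_n$, the classes $(w^l\theta)g$ and $\theta(w^lg)$ agree in $\ul F^\xi$. This is because a map from a free $G$-spectrum to $EG_+\wedge X$ is determined by its projection to $X$.

\begin{proof}[Proof of Proposition~\ref{far}]
Let $C_0$ be the value of $C$ used up to~(\ref{near}). Apply Theorem~\ref{per}(a) with $J=\delta+C_0$, and put $l=\max(k-\ell,0)$. If $C$ is large enough in terms of $C_0$ and $i_0$, the hypotheses and Lemma~\ref{euler}(b) give
$$w^l\te(\xi)=\iota_*\epsilon(a-2l+2i_0,\;b-2l+2i_0,\;c+2l-2i_0)=0 .$$
If $l=0$ we are done. Otherwise put $n=6k+J$. By~(\ref{near}), $\te(\xi)$ comes from $F_n^\xi$, and $w^l\te(\xi)$ is already zero in $F_{n-6l}^{\xi+lW}$. Writing $\two^k=w^l\theta$, we get $\two^k\te(\xi)=\theta(w^l\te(\xi))=0$.
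\end{proof}

Proposition~\ref{terminal} needs a calculation at height one. Let $\mathbf L$ denote localization with respect to $2$-local $K$-theory. Put
$$\xi_0=(q+1,q+1,2q+1),\qquad \xi_1=(q+3,q+1,2q+1).$$

\begin{lemma}\label{heightone}
The map $x^2\colon\pi_{-1}\mathbf LT^{\xi_1}\to\pi_{-1}\mathbf LT^{\xi_0}$ is zero.
\end{lemma}

\begin{proof}
Let $\xi$ have all three entries odd. Then $\xi$ is orientable, and the bottom cell $S^{-d(\xi)}\to T^\xi$ is a rational equivalence. We claim that the $2$-adic $K$-cohomology of $T^\xi$ is free of rank one, and that it restricts nontrivially to the bottom cell.

By the Thom isomorphism we may take $\xi=L_1+L_2+L_3$. Let $\sigma$ be the sign character of $H=\ker L_3$. There is a cofiber sequence
$$BH^{2\sigma}\to\P^\infty\wedge\P^\infty\to T^\xi .$$
The $K$-cohomology of the middle term is $\Z_2^\wedge$, in even degree. Its generator maps to $r$ times the Thom class, for some $r\in\Z_2^\wedge[\sigma]/(\sigma^2-1)$. Restriction to the zero section gives $r(1-\sigma)=(1-\sigma)^2$, and restriction to the bottom cell shows that $r$ has augmentation zero. So $r=1-\sigma$. Thus $K^0T^\xi=0$, and $K^1T^\xi$ is free on the boundary of the Thom class. This generator has degree $\pm2$ on the bottom cell, which proves the claim.

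By~\cite{HMS} it follows that $L_{K(1)}T^\xi\simeq\Sigma^{-d(\xi)}\kappa(\xi)$, where $\kappa(\xi)$ lies in the exotic part of the $K(1)$-local Picard group. That group is $\Z/2$, and it is detected by $KO$. As $4L_i$ is spin, $\kappa(\xi)$ depends only on $\xi$ modulo $4$. It is unchanged by automorphisms of $G$. Moreover $\kappa(-\xi)=\kappa(\xi)^{-1}$, because $K(1)$-local homotopy orbits and homotopy fixed points agree~\cite{HSa}. Modulo $4$ we have $\xi_0\equiv L_3-L_1-L_2$ and $-\xi_1\equiv L_2-L_1-L_3$. Hence $\kappa(\xi_0)=\kappa(\xi_1)$.

Therefore $L_{K(1)}(x^2)$ is an element of $\pi_{-2}L_{K(1)}S=0$. Finally, the rational homotopy of $L_{K(1)}T^{\xi_0}$ lies in degrees $-1$ and $-2$, and the bottom cell is nonzero in it. So the fracture square shows that $\pi_{-1}\mathbf LT^{\xi_0}\to\pi_{-1}L_{K(1)}T^{\xi_0}$ is injective.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{terminal}]
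Sanderson~\cite{S} proved that $\P^{q+3}$ immerses in $\mathbb{R}^{2q}$. Restricting the resulting biequivariant map, we get $\epsilon(\xi_1)=0$.

Let $\mathbf CT^\xi$ be the fiber of $T^\xi\to\mathbf LT^\xi$. Since $F^\xi$ is $\mathbf L$-acyclic, $\pi$ lifts uniquely to $F^\xi\to\mathbf CT^\xi$. The image of $\te(\xi_1)$ in $\pi_{-2}\mathbf CT^{\xi_1}$ comes from $\pi_{-1}\mathbf LT^{\xi_1}$. By Lemma~\ref{heightone}, $\te(\xi_0)=x^2\te(\xi_1)$ maps to zero in $\pi_{-2}\mathbf CT^{\xi_0}$.

So $\te(\xi_0)$ lifts to the fiber of $F^{\xi_0}\to\mathbf CT^{\xi_0}$. This fiber is $\mathbf L$-acyclic. By the height one telescope theorem~\cite{Ma}, it is a filtered colimit of finite spectra of type at least $2$. By compactness there are such a finite spectrum $Y$, an integer $J>C$, and a factorization of $\te(\xi_0)$ as
$$S^{-2}\longrightarrow Y\stackrel{g}{\longrightarrow}F_J^{\xi_0},\qquad\mbox{with }\ \pi g\colon Y\to T_J^{\xi_0}\ \mbox{ null}.$$

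Apply Theorem~\ref{per}(b) with this $J$. We take $k$ so large that $kW$ is stably trivial over $B_J$. By~(\ref{near}) and induction on $i$,
$$\two^{ik}\,\te(\xi_0-ikW)=v\cdot\two^{(i-1)k}\,\te(\xi_0-(i-1)kW)=v^i\,\te(\xi_0)$$
in $\pi_{-2,ik}\,\ul F_J^{\xi_0-ikW}$. A trivialization of $kW$ identifies $F_J^{\xi_0-ikW}$ with $\Sigma^{-6ik}F_J^{\xi_0}$, and likewise for $T_J$, compatibly with $\pi$. Under this identification $v$ becomes a self map of $F_J^{\xi_0}$. By induction over the cells of $B_J$, it is a $v_2$-self map.

Let $v_Y$ be a $v_2$-self map of $Y$. By~\cite[Corollary~3.8]{HS}, there are $i,i'>0$ with $v^ig=gv_Y^{i'}$. Hence $\pi v^{ij}g=\pi gv_Y^{i'j}=0$ for all $j$, and we take $D=ik$.
\end{proof}

For Proposition~\ref{expand} we need a lift of the identity $z^N=(x+y)^N$. Fix $n\geq0$. The spheres $S^{i,f}$ with $i\geq0$ generate a $t$-structure on synthetic spectra which is compatible with the tensor product. Let $\Lambda$ be the $n$-truncation of $\ul S$ for it. This is a commutative algebra whose homotopy is that of $\ul S$ in stems at most $n$, and zero in higher stems. For $\eta$ a combination of the $2L_i$, put
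$$\mathcal R^\eta_r=[\,\ul{BG}^{-\eta},\,\Lambda/\tau^r\,].$$
These groups form a commutative ring $\mathcal R_r$, graded by $\eta$. They do not change if the Thom spectrum $BG^{-\eta}$ is replaced by its $(n+2)$-skeleton. On its $n$-skeleton, maps to $\Lambda/\tau^r$ are the same as maps to $\ul S/\tau^r$.

Let $V\colon\mathcal R_r\to\mathcal R_{r+1}$ be induced by $\two$ and the map $\tau\colon\Sigma^{0,-1}\ul S/\tau^r\to\ul S/\tau^{r+1}$. If a bar denotes reduction from $\mathcal R_{r+1}$ to $\mathcal R_r$, then
\begin{equation}\label{V}
\overline{Va}=2a,\qquad (Va)\,b=V(a\bar b).
\end{equation}

\begin{lemma}\label{witt}
Let $N_1>n+2$ be a power of $2$, let $r\geq1$, and put $N=2^rN_1$ and $l(i)=\nu\binom Ni$. There are $U_i\in\mathcal R_{r+1-l(i)}$ such that $z^N\in\mathcal R_r$ is the reduction of
$$\sum_{N_1\mid i,\;\,0\leq i\leq N}V^{l(i)}(U_i)\,x^iy^{N-i}\in\mathcal R_{r+1}.$$
\end{lemma}

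\begin{proof}
The Thom classes of $N_1(L_1-L_3)$ and $N_1(L_2-L_3)$ are annihilated by all Steenrod operations of positive degree on the $(n+2)$-skeleton. So they define $U,U'\in\mathcal R_1$. We have $z^{N_1}=Ux^{N_1}+U'y^{N_1}$ in $\mathcal R_1$, because this holds in cohomology. By the Leibniz rule, every square in $\mathcal R_j$ lifts to $\mathcal R_{j+1}$. Squaring therefore gives the case $r=1$.

Let $b\in\mathcal R_{r+1}$ be the sum for a given $r$. Then $z^N-b$ lies in the kernel of reduction, which has square zero and is killed by $2$. So $z^{2N}=b^2$ in $\mathcal R_{r+1}$. We must lift each term of $b^2$ to a term of the required form in $\mathcal R_{r+2}$.

The squares of the terms with $i=0$ and $i=N$ lift, and no power of $V$ is required for them. For $0<i<N$ and $l=l(i)\geq1$, (\ref{V}) gives $V^l(U_i)^2=2^lV^l(U_i^2)$. This is the reduction of an element in the image of $V^{l+1}$, while $\nu\binom{2N}{2i}=l$. By~(\ref{V}) again, the coefficient $2V^{l(i)}(U_i)V^{l(j)}(U_j)$ of a mixed term is the reduction of an element in the image of $V^{1+\max(l(i),l(j))}$. This suffices, since $\nu\binom{2N}{i+j}\leq1+\max(l(i),l(j))$.
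\end{proof}

\begin{proof}[Proof of Proposition~\ref{expand}]
We first let $\mathcal R_r$ act on the groups $\Pi$. Suppose that $(\xi+\eta,k)$ has defect $\delta$, where $n\geq\delta+C$ and $6r\geq\delta+C$. The diagonal $F^\xi\to F^{\xi+\eta}\wedge BG^{-\eta}$ sends $g\in\Pi(\xi,k)$ to a class which comes uniquely from the $n$-skeleton of the second factor. This follows from Lemma~\ref{line}, by the same estimate as in~(\ref{near}). Evaluating $U\in\mathcal R^\eta_r$ on that skeleton gives
$$U\cdot g\in\pi_{-2,k}(\ul F^{\xi+\eta}/\tau^r)=\Pi(\xi+\eta,k).$$
This action commutes with $\tau$ and $\two$. By naturality, $(U\mu)\cdot g=U\cdot(\mu g)$ for any monomial $\mu$ in $x^2,y^2,z^2$. By the definition of $V$, we have $V^l(U)\cdot g=\tau^l\,U\cdot(\two^lg)$.

Next we find out when $U$ preserves negligibility. Suppose that $\eta$ has dimension zero and is stably trivial over $B_J$. The groups $[\ul B_{J+},\ul S/\tau^r]$ are finite, and their inverse limit is the $2$-completion of $\pi^0(B_{J+})$. So there is an $r_1\geq C$, depending only on $J$, such that every class modulo $\tau^{r_1}$ agrees modulo $\tau^C$ with a stable cohomotopy class. In defect at most $1$, the action of $U$ depends only on its restriction to $B_J$ modulo $\tau^C$. Hence, if $U$ is defined modulo $\tau^{r_1}$, it acts there as cap product with a stable cohomotopy class of $B_J^{-\eta}$. Such a cap product commutes with $\pi\colon F_J\to T_J$. Since $U$ also commutes with $\tau$, it preserves negligible elements wherever it acts.

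Now take $n=\max(6e+1+C,\,J)$. Let $N_1$ be the least power of $2$ exceeding $n+2$ for which all the $N_1L_i$ are stably trivial over $B_J$. For a suitable $C_J$, the hypothesis gives $N=2^rN_1$ with $r\geq e+C+r_1$. The defect of $(\xi+NL_3,k)$ is at most $6e+1$, so we may apply Lemma~\ref{witt} to $\two^k\te(\xi)$. This gives
$$\two^k\te(\xi+NL_3)=\sum_i\tau^{l(i)}\,U_i\cdot\two^{\,k+l(i)}\,\te\big(\xi+iL_1+(N-i)L_2\big).$$
The terms with $l(i)\geq e+C$ vanish by~(\ref{near}). In the other terms $r-l(i)\geq r_1$, so $U_i$ preserves negligibility. Hence the sum is negligible.
\end{proof}

\appendix
\section{Comparison with previous results}

For the integers $n$ of Theorem~\ref{main} we have
$$\Imm(\P^n)=2n-6(\alpha(m)-1),\qquad \alpha(n)\leq\alpha(m)+\log_2\alpha(m).$$
So these immersions improve on Milgram's by at least $5\alpha(m)-O(\log\alpha(m))$ dimensions. Obstruction theory had improved on Milgram's immersions by a few dimensions in various cases; see~\cite{DDGM} and the references there.

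The residues of $m$ and $\alpha(m)$ modulo a fixed power of $2$ are asymptotically uniform and independent. So Theorem~\ref{nonimm} improves~(\ref{davis}) for a set of $m$ of density one. Some hypothesis is needed, since for $\alpha(m)=1$ its conclusion contradicts Whitney's immersion theorem. In certain congruence classes, (\ref{davis}) had been improved by two or more dimensions using $tmf$~\cite{BDM} and $ER(2)$~\cite{KW}. Theorem~\ref{main} shows that an improvement by two dimensions fails for a positive proportion of $m$.

\begin{proof}[Proof of Corollary~\ref{density}]
Choose $m=2^h+2^Km'$ with $m'$ uniformly distributed in $[0,2^L)$. As $L\to\infty$, the probability of (ii) tends to $1/D$. Condition (iii) holds for $j\leq K$. For $j>K$, the probability that it fails at $j$ is at most that of obtaining more than $2j/3-1$ heads in $j$ tosses of a fair coin. This decreases exponentially in $j$. So, for $K$ large, (iii) fails with probability less than $1/(3D)$.

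Thus, for all large $L$, at least $2^L/(2D)$ values of $m<2^{K+L}$ satisfy (i)--(iii). They give distinct values of $n$, because $n$ and $\Imm(\P^n)$ together determine $m$. Since $n<4m$, the corollary follows.
\end{proof}

\end{document}
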